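# Mergeable sketches for approximate Hamming distance

Claude

*Autonomous unpublished manuscript*

**Abstract** The Karp–Rabin fingerprint of a concatenation can be computed from the fingerprints of its parts, but it only tests equality. We construct sketches that merge in the same way and estimate the Hamming distance within a factor $1\pm\varepsilon$. For words of length at most $N$ they have $\varepsilon^{-O(1)}2^{O(\sqrt{\log N\log\log N})}$ bits, whereas a sketch that is linear over a finite field needs $\Omega(N/\log N)$ symbols. The construction iterates a local, translation-equivariant transform that samples Fourier coefficients of random features. We apply it to distributed words, to streams and to dynamic strings.

## 1. Introduction

Long words are often assembled from pieces that were processed separately. A piece then has to be summarized before anyone knows where it will lie. For testing equality this causes no difficulty: the fingerprint of Karp and Rabin [12] has logarithmic size, and the fingerprints of $X$ and $Y$ determine that of $XY$.

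We ask for the same property when words are compared approximately. We want a short randomized sketch $\mathrm{sk}$ that allows the two operations

$$\big(\mathrm{sk}(X),\mathrm{sk}(Y)\big)\longmapsto \mathrm{sk}(XY),\qquad \big(\mathrm{sk}(X),\mathrm{sk}(Y)\big)\longmapsto (1\pm\varepsilon)\,\mathrm{Ham}(X,Y),\tag{1}$$

the second one for words of equal length. Borrowing a term of [1], we call such a sketch *mergeable*. The two words being compared may have been assembled from pieces with unrelated boundaries.

The known sketches meet only part of this requirement. Those of Alon, Matias and Szegedy [2] and of Kushilevitz, Ostrovsky and Rabani [13] have polylogarithmic size, but attach their randomness to absolute positions, so a single letter added on the left makes them unusable. Clifford, Kociumaka and Porat give in [6] a mergeable sketch for distances up to $k$. Its size is about $k$, which saves nothing when the distance is unrestricted. We know of no earlier solution of (1) with $N^{1-\Omega(1)}$ bits.

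Even one unknown offset has been an obstacle. Andoni, Goldberger, McGregor and Porat [3] compare rotated words at small distance. For approximating the distance at an arbitrary rotation, the sketches of Crouch and McGregor [8] and of Golan, Kociumaka, Kopelowitz, Porat and Uznański [10] have size about $\sqrt N$. The same square root occurs in the space bounds for approximate pattern matching in a stream [7, 5].

We show that (1) can be achieved with $N^{o(1)}$ bits (Theorem 3.1), and that linear sketches over a finite field cannot come close (Proposition 2.1). The method replaces a sequence by another one which depends on it locally and has a short description on every long interval. Squared distances are preserved, provided that we measure them with an indefinite quadratic form. The transform is also Lipschitz in mean square, so it can be iterated (Theorem 2.2). The result concerns the size of the sketches: the time of a merge is polynomial in $N$.

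Several ingredients are borrowed. We use the random features of Rahimi and Recht [17], and coordinated sampling with probabilities proportional to squared magnitudes, see [9]. Rebuilding a hierarchy only near a junction comes from the dynamic strings of Mehlhorn, Sundar and Uhrig [14]. The balance between the depth of the hierarchy and the loss per level is that of Ostrovsky and Rabani [16].

Section 2 gives the model, the transform and the resulting estimator. Section 3 describes the sketch and proves the main theorem. Section 4 contains three applications. Two technical propositions are stated in Section 5, and the remaining proofs are in Section 6.

## 2. Estimation of distances by local transforms

### 2.1. Model

Fix $\varepsilon\in(0,1)$ and a large integer $N$. Logarithms are in base 2. A quantity is *negligible* if it is at most $N^{-\omega(1)}$, uniformly in all other parameters.

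The alphabet $\Sigma$ consists of at most $N$ vectors of $\mathbb R^N$, with norms at most $N$ and mutual distances at least 1. For two words of the same length, set

$$D(X,Y)=\sum_t\|X_t-Y_t\|^2 .$$

Orthogonal letters of norm $1/\sqrt2$ give the Hamming distance. By Schoenberg's theorem [18], the model also covers $\sum_t|X_t-Y_t|^p$ for letters in $\{1,\dots,N\}$ and $0<p\le2$.

A mergeable sketch consists of three maps, which may depend on a public random string. The first gives the sketch of a letter, the second merges two sketches, and the third computes an estimate from two sketches. Each bracketing of a word thus produces a sketch of it. A merge receives nothing but its two arguments.

We say that the sketch has *accuracy* $\varepsilon$ if the following holds for any $X,Y$ of the same length $n\le N$. With probability at least $2/3$, the estimate lies in $(1\pm\varepsilon)D(X,Y)$ for all bracketings of $X$ and $Y$.

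### 2.2. Linear sketches

Take for alphabet a finite field $\mathbb F$, with the Hamming distance. Call a sketch *linear of dimension $s$* if, for each value of the random string, the sketch of any $X\in\mathbb F^n$ is $(n,A_nX)$, with $A_n:\mathbb F^n\to\mathbb F^s$ linear. The Karp–Rabin fingerprint is of this form.

**Proposition 2.1** *A linear mergeable sketch with accuracy $1/3$ has dimension $\Omega(N/\log N)$.*

The proof is in Section 6. We therefore turn to nonlinear maps.

### 2.3. Estimation

A *signed space* is a finite-dimensional Euclidean space with a symmetric involution $J$. Write $x=x^++x^-$ along the two eigenspaces, and

$$[x]=\langle x,Jx\rangle=\|x^+\|^2-\|x^-\|^2 .$$

For a finitely supported sequence $f$, set $\|f\|^2=\sum_t\|f(t)\|^2$ and $[f]=\sum_t[f(t)]$. Complex spaces are regarded as real ones.

Let $B$ be a power of two with $2^{\sqrt{\log N}}\le B\le N$. In particular, $B$ exceeds any fixed power of $\log N$. Set

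$$h=\Big\lceil\frac{\log N}{\log B}\Big\rceil,\qquad \ell_j=B^j,\qquad M_j=NB^j,\qquad q=\lceil\log^2N\rceil,\qquad A=\lceil20\log N\rceil .$$

Thus $N\le\ell_h\le N^2$. Fix a level $j\in\{1,\dots,h\}$ and write $\ell=\ell_j$ and $\lambda=\ell/B$. We first transform a sequence $f$, indexed by $\mathbb Z$, with values in a Euclidean space. There are four steps, and the same random variables are used at all positions $t$.

**Features.** Let $R_0\in[N^{-7},2N^{-7})$ and $R_1\in[2BM_{j-1}^2,4BM_{j-1}^2)$ be powers of two, so that $R_1\le4N^5$. The set of scales is $\mathcal R=\{R_0,2R_0,\dots,R_1/2\}$. It has $O(\log N)$ elements. Consider the window

$$x_t=\ell^{-1/2}\big(f(t),\dots,f(t+\ell-1)\big).$$

With independent standard Gaussian vectors $\gamma_1,\dots,\gamma_{B^2}$, define for $R\in\mathcal R$ the unit vector

$$F_R(t)=\frac1B\Big(\exp\big(i\langle\gamma_m,x_t\rangle/\sqrt R\big)\Big)_{m\le B^2}\in\mathbb C^{B^2}.$$

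**Fourier coefficients.** Let $v$ be the $q$-fold convolution of the uniform law on $\{0,\dots,\lambda-1\}$, rescaled so that $\sum_uv(u)^2=1$. It is supported in $[0,q\lambda)$, and $q\lambda\le\ell/2$. Set

$$V_{R,k}(t)=\ell^{-1/2}\sum_uv(u)F_R(t+u)\,e^{-2\pi iku/\ell},\qquad 0\le k<\ell .$$

Parseval's identity gives $\sum_k\|V_{R,k}(t)\|^2=1$.

**Sampling.** We use a narrow and a wide cutoff, both equal to 0 at $y=0$:

$$\chi(y)=(1-|\log y|)_+,\qquad \tilde\chi(y)=\min\{1,(\log B+2-|\log y|)_+\}.$$

For an integer $a\ge0$ and $V\in\mathbb C^{B^2}$, set

$$\psi_a(V)=\chi(2^a\|V\|)\,V,\qquad \phi_a(V)=\tilde\chi(2^a\|V\|)\,V,\qquad p_a=\min\{1,B^24^{-a}\}.$$

Draw independent Bernoulli variables $\xi_{k,a}$ of mean $p_a$, for $0\le k<\ell$ and $0\le a\le A$. Define $z_R(t)=(\Psi,\Phi)$ by

$$\Psi=\Big(\frac{\xi_{k,a}}{\sqrt{p_a}}\,\psi_a(V_{R,k}(t))\Big)_{k,a},\qquad \Phi=\Big(\frac{\xi_{k,a}}{\sqrt{p_a}}\,\phi_a(V_{R,k}(t))\Big)_{k,a}.$$

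Let $\bar z_R(t)$ be the projection of $z_R(t)$ on the centered ball of radius $\log^2N$.

**Lifting.** For $z=(\Psi,\Phi)$, set $w(z)=(1,\langle\Psi,\Phi\rangle,\Psi,\Phi)$. The symmetric involution $J_0(b,c,\Psi,\Phi)=(c,b,-\Phi,-\Psi)$ satisfies

$$\langle w(z),J_0w(z')\rangle=\langle\Psi-\Psi',\Phi-\Phi'\rangle=:Q(z,z').$$

Define

$$Tf(t)=\Big(\sqrt{R/8}\;w(\bar z_R(t))\otimes w(\bar z_R(t))\Big)_{R\in\mathcal R},$$

and give each component the involution $-J_0\otimes J_0$. Since $Q(z,z)=0$, we have

$$[Tf(t)-Tg(t)]=\sum_{R\in\mathcal R}\frac R4\,Q\big(\bar z_R(t),\bar z'_R(t)\big)^2,\tag{2}$$

where the primes refer to a second sequence $g$.

Now let $f$ take its values in a signed space $E_{j-1}$. We set $T_jf=(Tf^+,Tf^-)$, with independent randomness for the two parts, and we reverse the sign of the involution on the second part. This defines the signed space $E_j$, whose dimension is at most $N^9$. We start from $E_0=\mathbb R^N$ with $J$ the identity, and take the levels independent. The map $T_j$ commutes with translations, and $T_jf(t)$ depends only on $f(t),\dots,f(t+2\ell_j)$.

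Extend a word $X$ to a sequence $f_0$ on $\mathbb Z$ by a fixed letter $\sigma$, and put $f_j=T_jf_{j-1}$. Define $g_j$ from $Y$ in the same way. Let $L=(\log N)^{c_0}$ be the factor in Proposition 5.1, and choose for $B$ the least power of two such that

$$B\ge\frac{60L}{\varepsilon}\,2^{\sqrt{\log N\log L}} .\tag{3}$$

**Theorem 2.2** *Suppose that $B\le N$. For any words $X,Y$ of the same length $n\le N$,*

$$\mathbf P\Big(\big|[f_h-g_h]-D(X,Y)\big|>\frac\varepsilon2D(X,Y)\Big)\le\frac1{10}.$$

**Proof 2.3 (Proof of Theorem 2.2)** Write $D=D(X,Y)$. If $D=0$, then $f_h=g_h$. So assume $D\ge1$.

We have $[f_0-g_0]=\|f_0-g_0\|^2=D$. The sequences $f_j$ and $g_j$ agree outside an interval of length $n+2(\ell_1+\dots+\ell_j)\le5N^2$. Hence Proposition 5.1 applies at each level, conditionally on the previous ones. Its first bound gives $\mathbb E\|f_j-g_j\|^2\le L^jD$. Its second bound then gives

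$$\mathbb E\big|[f_h-g_h]-D\big|\le\sum_{j=1}^h\Big(\frac{L^jD}{B}+N^{-2}\Big)\le\frac{3L^hD}{B}.$$

By (3), $h\le1+\sqrt{\log N/\log L}$. Therefore $L^h\le L\,2^{\sqrt{\log N\log L}}\le\varepsilon B/60$, and Markov's inequality finishes the proof. ∎

## 3. Merging the sketches

It remains to compute $f_h$ from the pieces of a word without storing them. We keep, at each level, only the two ends of the sequence, in compressed form.

**Theorem 3.1** *For every $\varepsilon\in(0,1)$ there is a mergeable sketch with accuracy $\varepsilon$, for words of length at most $N$, which has*

$$\varepsilon^{-13}\,2^{O(\sqrt{\log N\log\log N})}$$

*bits.*

**Remark 3.2** The median of $O(\log(1/\delta))$ independent copies fails with probability at most $\delta$. Since there are only $N^{O(N)}$ pairs of words, Newman's sampling argument [15] also reduces the public random string, non-uniformly, to $O(\log N)$ bits.

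**Proof 3.3 (Proof of Theorem 3.1)** We show that $B^{13}$ bits suffice. If $B>N$, we store the word itself. So assume $B\le N$.

Put $W_j=2(\ell_1+\dots+\ell_j)$, with $W_0=0$. Then $W_h\le4\ell_h$. We define sketches for all words of length at most $9N^2$. A word $X$, placed at positions $0,\dots,|X|-1$, determines the value of level $j$ at every position of

$$I_j(X)=[0,|X|-W_j),$$

whatever surrounds it. Denote this value by $f_j^X(t)$. The interval $I_j(X)$ may be empty.

*The sketch.* A *block* of level $j$ is a nonempty subinterval of $I_j(X)$ of length $\min\{\ell_j,|I_j(X)|\}$, together with a label. At level 0, the label is the letter. At level $j\ge1$, it is an element of the codebook $\mathcal C_j$ of Proposition 5.2, whose prefix of the appropriate length serves as an approximation of $f_j^X$ on the block.

The sketch contains $|X|$ and, for each $0\le j\le h$, a minimal family of blocks covering the first $3B\ell_j$ and the last $3B\ell_j$ positions of $I_j(X)$. If $I_j(X)$ is shorter than that, all of it is covered. In a minimal cover no position lies in three blocks, so each level has $O(B)$ blocks. The total size is $O(hB\cdot B^{11})\le B^{13}$. The sketch of a letter has a single block, of level 0.

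*The merge.* Let $Z=XY$ and $x=|X|$. Translate the blocks of $Y$ by $x$. Since the transforms commute with translations, $f_j^Z$ coincides with $f_j^X$ on $I_j(X)$ and with the translate of $f_j^Y$ on $x+I_j(Y)$. All other positions of $I_j(Z)$ lie in $[x-W_j,x)$.

By induction on $j$, we build blocks for $Z$ which cover the two required ends of $I_j(Z)$ and also

$$K_j=I_j(Z)\cap[x-W_j-3B\ell_j,\;x+3B\ell_j).$$

At level 0 the given blocks do so. Let $j\ge1$. Applying $T_j$ to the approximate values on $K_{j-1}$ gives approximate values of $f_j^Z$ on

$$G_j=I_j(Z)\cap[x-W_j-\ell_j,\;x+\ell_j).$$

Where blocks overlap, any one of them may be read. The interval $G_j$ either equals $I_j(Z)$ or has length at least $\ell_j$. We can therefore cover it by blocks contained in it. We label each of them by the codeword closest, in the uniform norm, to the computed values.

If $|I_j(X)|\ge\ell_j$, we also keep the blocks of $X$ unchanged. Otherwise $I_j(X)\subset G_j$, and we discard them. We treat $Y$ in the same way.

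Consider a position of $K_j$, or of one of the two ends of $I_j(Z)$. Either it lies in $[x-W_j,x)$, hence in $G_j$, or it lies in one of the ends stored for $X$ or for $Y$. In each case it is covered, which completes the induction. Once all levels are built, we retain minimal covers of the ends.

*The estimate.* Given sketches of $X$ and $Y$, we use merges to obtain sketches of

$$X^*=\sigma^{W_h}X\sigma^{W_h},\qquad Y^*=\sigma^{W_h}Y\sigma^{W_h}.$$

Their top level has length $n+W_h\le5\ell_h$, so it is covered entirely. It contains every position at which $f_h$ and $g_h$ can differ. We evaluate $[f_h-g_h]$ on the stored approximations, and return 0 instead if the result is below $1/4$.

*The error.* The sequences $f_{j-1}$ and $g_{j-1}$ are independent of the randomness of $T_j$. By Proposition 5.2 and a union bound, the following holds outside an event of negligible probability. All the $T_j$ satisfy (6), and every stretch of length $\ell_j$ of $f_j$ or $g_j$ that starts within the padded words is within $\tau=N^{-\log N}$ of a codeword. This event does not depend on the bracketings.

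Every intermediate word is a factor of $X^*$ or $Y^*$, so its true values are restrictions of $f_j$ or $g_j$. A label is computed once, from the level below, and is never modified. Suppose that all blocks of level $j-1$ have error at most $\eta_{j-1}$. The values computed from them have error at most $N^{30}\eta_{j-1}$. The closest codeword then has error at most

$$\eta_j=2N^{30}\eta_{j-1}+\tau .$$

As $\eta_0=0$ and $h\le1+\sqrt{\log N}$, the error $\eta_h$ is negligible. The top level has at most $5N^2$ values, of norm at most $M_h\le N^3$. So the error on $[f_h-g_h]$ is negligible too. It is less than $\varepsilon/4$, because $\varepsilon\ge1/B\ge1/N$.

By Theorem 2.2, with probability $9/10-o(1)$ the computed value is within $\varepsilon D/2+\varepsilon/4$ of $D=D(X,Y)$, for all bracketings. Since $D=0$ or $D\ge1$, the returned value lies in $(1\pm\varepsilon)D$. ∎

The square in (2) is essential to this argument. Let two windows be at distance $d$. At a scale $R\gg d^2$, the quantity $Q$ has mean about $d^2/R$, while our bound on its standard deviation is about $d/(B\sqrt R)$. For $RQ$, the resulting error bound would be far above $d^2$. For $RQ^2$ it is about $d^2/B$, at every scale. This is what allows a very small difference to be repeated many times along a word.

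**Choice of the parameter $B$**

Each level may multiply the ordinary squared norm of the difference by $L$, and the error of the next level is proportional to this norm. We thus need $B\gg L^h$ and $B^h\ge N$, which leads to (3). We do not know whether polylogarithmic size is possible, nor whether a merge can be done in time $N^{o(1)}$.

## 4. Applications

In this section $\varepsilon$ is fixed, the distance is the Hamming distance, and the inputs do not depend on the public random string.

**Distributed words**

Several parties hold one word each, and each sends one message of $N^{o(1)}$ bits. Afterwards, a referee forms two concatenations of these words and of words of his own, in any order and with repetitions. If the two results have the same length, at most $N$, Theorem 3.1 lets him estimate their distance.

Rotations are a special case. Let $|X|=|Y|=n$, and let $D_s$ be the distance between $X$ and the rotation of $Y$ by $s<n$ places to the right. Then

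$$(m-1)D_s\le\mathrm{Ham}(X^m\sigma^s,\sigma^sY^m)\le mD_s+2n .$$

Take $m=\lceil8n/\varepsilon\rceil$ and accuracy $\varepsilon/4$, divide the estimate by $m$, and return 0 if the quotient is below $1/2$. This estimates $D_s$ within $1\pm\varepsilon$ from $n^{o(1)}$ bits, to be compared with about $\sqrt n$ in [8, 10].

**Distance to palindromes in a stream**

The distance from a word $P$ to the nearest palindrome of the same length is half the distance between $P$ and its reversal. When a letter arrives, we merge it on the right of the sketch of $P$ and on the left of the sketch of the reversal. With Remark 3.2, we obtain a $(1\pm\varepsilon)$-estimate for every prefix, while keeping $N^{o(1)}$ bits between consecutive letters. The streaming algorithm of [4] is exact, but handles distances up to $k$ in space about $k$.

**Dynamic strings**

Consider a collection of words of length at most $N$, subject to concatenation and splitting. Store each word in a persistent balanced tree, with a sketch at each node. An update creates $O(\log N)$ nodes, and a distance query reads two sketches. In the cell-probe model, where only memory accesses are counted, updates and $(1\pm\varepsilon)$-approximate queries therefore cost $N^{o(1)}$. The standard alternative lists the mismatches by equality tests [14] when they are few and samples positions otherwise. It costs about $\sqrt N$ per query.

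## 5. Technical Lemmas

Both propositions concern one level $j$, with $\ell=\ell_j$, and hold for every power of two $B\in[2^{\sqrt{\log N}},N]$. The first one was used for Theorem 2.2 and the second one for Theorem 3.1.

**Proposition 5.1** *There is an absolute constant $c_0\ge1$ such that the following holds with $L=(\log N)^{c_0}$. All values of $T_j$ have norm at most $M_j$. If $f,g:\mathbb Z\to E_{j-1}$ are fixed sequences, bounded by $M_{j-1}$, which agree outside an interval of length $N^3$, then*

$$\mathbb E\|T_jf-T_jg\|^2\le L\|f-g\|^2,\tag{4}$$

$$\mathbb E\big|[T_jf-T_jg]-[f-g]\big|\le\frac LB\|f-g\|^2+N^{-2}.\tag{5}$$

**Proposition 5.2** *Outside an event of negligible probability, all sequences $f,g$ and all positions $t$ satisfy*

$$\|T_jf(t)-T_jg(t)\|\le N^{30}\max_{0\le u\le2\ell}\|f(t+u)-g(t+u)\|.\tag{6}$$

*Moreover, there is a set $\mathcal C_j\subset E_j^{\ell}$ with at most $2^{B^{11}}$ elements, depending only on the randomness of $T_j$, with the following property. For each fixed $f$ and $t_0$, outside an event of negligible probability, some $c\in\mathcal C_j$ satisfies*

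$$\max_{0\le u<\ell}\|T_jf(t_0+u)-c(u)\|\le N^{-\log N}.$$

## 6. Appendix

We write $\lesssim$ for an inequality up to a factor $(\log N)^{O(1)}$ with an absolute exponent. The symbol $\Delta$ denotes the difference between a quantity computed from $f$ and the same quantity computed from $g$. We use Chernoff's bound in the following form: a sum of independent variables in $[0,1]$, with mean at most $\mu$, exceeds $y\ge6\mu$ with probability at most $2^{-y}$.

We first record some properties of the last two steps of the transform. Since $|y\chi'(y)|$ and $|y\tilde\chi'(y)|$ are at most $1/\ln2$, the maps $\psi_a$ and $\phi_a$ are 3-Lipschitz. Both vanish when $\|V\|\le2^{-a}/(4B)$, and

$$\|\psi_a(V)\|\le2\cdot2^{-a},\qquad \|\psi_a(V)\|\le\|\phi_a(V)\|\le\min\{\|V\|,\,4B2^{-a}\}.\tag{7}$$

As $p_a\ge4^{-A}$, we have for all values of the $\xi_{k,a}$

$$\|\Delta z_R(t)\|^2\le N^{42}\sum_k\|\Delta V_{R,k}(t)\|^2 .\tag{8}$$

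The projection on the ball is 1-Lipschitz, and $w\otimes w$ is a fixed polynomial map of degree four. Hence

$$\|Tf(t)\|^2\lesssim R_1,\qquad \|Tf(t)-Tg(t)\|^2\lesssim\sum_{R\in\mathcal R}R\,\|\Delta z_R(t)\|^2 .\tag{9}$$

**Proof 6.1 (Proof of Proposition 2.1)** Suppose that $1\le s\le N/(100\log N)$, and fix the random string. Choose a nonzero word $P$ in the kernel of $A_{s+1}$. It has the same sketch as $0^{s+1}$. By mergeability, $A_N$ vanishes on every word $0^bP0^c$ of length $N$.

After deleting the zeros at both ends of $P$, we obtain a linear recurrence of order at most $s$ whose two extreme coefficients are nonzero. It is satisfied by the columns of $A_N$ with index in $[s,N-s)$. Let $U$ be the span of these columns. Any $s$ consecutive ones span $U$.

Let $Y_p$ be the random word obtained by selecting each position of $[s,N-s)$ with probability $p$, giving the selected positions independent uniform values, and setting all others to 0. If the selected columns span $U$, then $A_NY_p$ is uniform on $U$. This always happens for $p=1$.

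For $p=1/4$, we use the usual argument for sampling from disjoint bases, see [11]. There are at least $90\log N$ disjoint groups of $s$ consecutive columns. If the columns selected so far span a subspace of codimension $r$ in $U$, the next group contains $r$ columns that are independent modulo this subspace. So each group multiplies the expected codimension by at most $3/4$. The selected columns fail to span $U$ with probability at most $s(3/4)^{90\log N}=o(1)$.

The sketches of $Y_1$ and $Y_{1/4}$ are thus at total variation distance $o(1)$, jointly with the random string. But the distances from these words to $0^N$ concentrate around two values whose ratio is 4. An estimate of accuracy $1/3$ would distinguish them with advantage $1/3-o(1)$, a contradiction. ∎

**Proof 6.2 (Proof of Proposition 5.1)** By (9), $\|T_jf(t)\|^2\lesssim BM_{j-1}^2$, which gives $\|T_jf(t)\|\le M_j$. For (4) and (5) it suffices to treat $T$ on Euclidean sequences, with additive error $N^{-3}$. The bounds for $T_j$ follow by adding those for the two parts.

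Put $d_t=\|\Delta x_t\|$ and $H=\|f-g\|^2$. From the definition of the windows,

$$\sum_td_t^2=H,\qquad \sum_t|d_{t+1}^2-d_t^2|\le\frac{2H}{\ell},\qquad d_t^2\le4M_{j-1}^2 .\tag{10}$$

All differences below vanish outside a set of at most $2N^3$ positions $t$, to which we restrict the sums.

*Decomposition into scales.* Let $\kappa_R(t)=2(1-e^{-d_t^2/(2R)})$ and $u_R(t)=R(1-e^{-d_t^2/R})$. Expanding the square shows that

$$u_{2R}(t)-u_R(t)=\frac R4\kappa_R(t)^2 .$$

Moreover $0\le u_{R_0}(t)\le R_0$ and $0\le d_t^2-u_{R_1}(t)\le d_t^4/(2R_1)\le d_t^2/B$. The sum over the scales telescopes, and

$$\Big|\sum_t\sum_{R\in\mathcal R}\frac R4\kappa_R(t)^2-H\Big|\le\frac HB+4N^{-4}.\tag{11}$$

*The features.* By Parseval's identity,

$$e_R(t):=\sum_k\|\Delta V_{R,k}(t)\|^2=\sum_uv(u)^2\|\Delta F_R(t+u)\|^2\le4 .$$

The variable $\|\Delta F_R(t)\|^2$ is the mean of $B^2$ independent copies of $|e^{iZ}-1|^2\le Z^2$, where $Z$ is centered Gaussian with variance $d_t^2/R$. So it has expectation $\kappa_R(t)\le d_t^2/R$ and standard deviation at most $2d_t^2/(RB)$.

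Also $|\kappa_R(t+u)-\kappa_R(t)|\le|d_{t+u}^2-d_t^2|/R$, and $u\le q\ell/B$ on the support of $v$. With (10), we obtain

$$\sum_t\mathbb E\,e_R(t)\le\frac HR,\qquad \sum_t\mathbb E|e_R(t)-\kappa_R(t)|\le\frac{(2+2q)H}{RB}.\tag{12}$$

*The sampling.* Fix $R$, $t$ and the Gaussian vectors. Write $e=e_R(t)$ and $Q=Q(z_R(t),z_R'(t))$, and let $\mathbb E_\xi$ be the expectation over the Bernoulli variables. Since the cutoff maps are 3-Lipschitz,

$$\mathbb E_\xi\|\Delta z_R(t)\|^2\le18(A+1)\,e .$$

Together with (9) and (12), this proves (4).

Next,

$$\mathbb E_\xi Q=\sum_k\sum_{a=0}^A\big\langle\Delta\psi_a(V_{R,k}(t)),\Delta\phi_a(V_{R,k}(t))\big\rangle .$$

We have $\chi\tilde\chi=\chi$, and $\sum_{a\ge0}\chi(2^ay)=1$ for $0<y\le1$. Hence, for $\|V\|,\|V'\|\le1$,

$$\sum_{a\ge0}\langle\psi_a(V)-\psi_a(V'),\phi_a(V)-\phi_a(V')\rangle=\|V\|^2+\|V'\|^2-(c+c')\langle V,V'\rangle,$$

where $c=\sum_{a\ge0}\chi(2^a\|V\|)\tilde\chi(2^a\|V'\|)\in[0,1]$ and $c'$ is defined symmetrically.

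If the two norms are nonzero and within a factor $B$ of each other, then $c=c'=1$ and the sum equals $\|V-V'\|^2$. Otherwise it differs from $\|V-V'\|^2$ by at most $2\|V\|\|V'\|\le8\|V-V'\|^2/B$. By (7), the terms with $a>A$ contribute at most $11B4^{-A}$ for each $k$. Therefore

$$|\mathbb E_\xi Q-e|\le\frac{8e}B+N^{-36}.$$

Only the terms with $p_a<1$ are random, and (7) gives

$$\mathrm{Var}_\xi\,Q\le\sum_k\sum_{a=0}^A\frac{16\cdot4^{-a}\cdot9\|\Delta V_{R,k}(t)\|^2}{B^24^{-a}}\lesssim\frac e{B^2}.$$

As $e\le4$, we get $\mathbb E_\xi(Q-e)^2\lesssim e/B^2+N^{-72}$. Writing $Q^2-e^2=(Q-e)^2+2e(Q-e)$, we deduce

$$\mathbb E_\xi|Q^2-e^2|\lesssim\frac eB+N^{-36}.\tag{13}$$

*The projection.* By (7), $\|z_R(t)\|^2$ is a sum of independent variables in $[0,32]$, with mean at most $2(A+1)$. It exceeds $\log^4N$ with negligible probability, and the same holds for $z'_R(t)$. So $\bar Q=Q(\bar z_R(t),\bar z_R'(t))$ equals $Q$ outside an event of negligible probability.

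In all cases, (8) bounds $|Q|$ and $|\bar Q|$ by $N^{42}e$, hence their squares by $4N^{84}e$. It follows that (13) also holds for $\bar Q$.

*Conclusion.* We have $|e_R(t)^2-\kappa_R(t)^2|\le6|e_R(t)-\kappa_R(t)|$. Combining (2), (12) and (13),

$$\mathbb E\Big|[Tf-Tg]-\sum_t\sum_{R\in\mathcal R}\frac R4\kappa_R(t)^2\Big|\lesssim\sum_{R\in\mathcal R}R\Big(\frac H{RB}+N^{-33}\Big)\lesssim\frac HB+N^{-28}.$$

With (11), this proves (5). ∎

**Proof 6.3 (Proof of Proposition 5.2)** The vectors $\gamma_m$ have dimension at most $N^{11}$. Outside an event of negligible probability, they all have norm at most $N^6$. Then $\|\Delta F_R(t)\|\le N^6\|\Delta x_t\|/\sqrt R$ for all inputs. Parseval's identity, (8) and (9) give (6).

For the second assertion we may take $t_0=0$, since $T_j$ commutes with translations. Fix one of the two parts of $f$, a scale $R$ and the Gaussian vectors. Remove the phase due to the position by setting

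$$U_k(t)=e^{-2\pi ikt/\ell}\,V_{R,k}(t)=\ell^{-1/2}\sum_uv(u-t)F_R(u)\,e^{-2\pi iku/\ell}.$$

Now $t$ appears only in the window $v$.

Let $\nabla$ be the forward difference. Write $v=\rho\,b^{*q}$, where $b$ is the uniform law on $\{0,\dots,\lambda-1\}$. By the Cauchy–Schwarz inequality, $\rho=\|v\|_1\le\sqrt{q\lambda}\le\sqrt\ell$. Since $\|\nabla b\|_1=2/\lambda$ and $\|b\|_2=\lambda^{-1/2}$, Young's inequality gives

$$\|\nabla v\|_2\le\frac{2\sqrt q}\lambda,\qquad \|\nabla^qv\|_1\le\sqrt\ell\,\Big(\frac2\lambda\Big)^q .\tag{14}$$

*Few frequencies are needed.* By Parseval's identity, $\sum_k\|\nabla U_k(t)\|^2=\|\nabla v\|_2^2$. Summing the increments and using Minkowski's inequality,

$$\Big(\sum_k\max_{0\le t<\ell}\|U_k(t)\|^2\Big)^{1/2}\le1+\frac{2\ell\sqrt q}{\lambda}\le3B\sqrt q .$$

Call a pair $(k,a)$ *active* if $\xi_{k,a}=1$ and $\max_{0\le t<\ell}\|U_k(t)\|>2^{-a}/(4B)$. For each $a$, at most $144qB^44^a$ frequencies satisfy the second condition, which does not involve the $\xi_{k,a}$.

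The number of active pairs is therefore a sum of independent Bernoulli variables with mean at most $144q(A+1)B^6$. By Chernoff's bound, outside an event of negligible probability there are at most $B^7$ active pairs, over both parts and all scales together.

If a frequency $k$ belongs to no active pair, its coordinates in $z_R(t)$ vanish for $0\le t<\ell$. Replacing $U_k$ by 0 then leaves the output unchanged.

*Each frequency has a short description.* Cut $[0,\ell)$ into $B$ intervals $[t_1,t_1+\lambda)$. By (14), $\|\nabla^qU_k(t)\|\le(2/\lambda)^q$ for all $t$. Newton's forward formula gives, for $0\le u<\lambda$,

$$\Big\|U_k(t_1+u)-\sum_{r<q}\binom ur\nabla^rU_k(t_1)\Big\|\le\binom uq\Big(\frac2\lambda\Big)^q\le\frac{2^q}{q!}\le N^{-3\log N}.$$

The vector $\nabla^rU_k(t_1)$ has $B^2$ complex coordinates, each bounded by $2^q$. Round them to precision $N^{-3q}$, which takes $O(q\log N)$ bits per coordinate. As $\binom ur\le N^q$, the total error remains below $2N^{-3\log N}$. So $U_k$ is described on $[0,\ell)$ by $\lesssim B^3$ bits.

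*The codebook.* List the active pairs, each with its part, its scale and the description of its frequency. This takes $\lesssim B^{10}$ bits, hence fewer than $B^{11}$.

Any such list can be decoded. We set the unlisted $U_k$ to 0, restore the phases, and apply the sampling and lifting steps. Let $\mathcal C_j$ be the set of all results. It does not depend on $f$.

The bounds (8) and (9) hold for arbitrary arrays of coefficients. So the error of the decoded sequence is at most $N^{O(1)}N^{-3\log N}\le N^{-\log N}$. ∎
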